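\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ent}{Ent}

\title{Two Tight Erd\H{o}s--Hajnal-type Bounds in Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Theorems of Erd\H{o}s--Hajnal type say that a non-universal hypergraph, one with no induced copy of some fixed hypergraph, contains much larger structured pieces than a random one. We find the correct order of magnitude in two such problems.

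We prove that for every $r\ge3$, a non-universal $r$-uniform hypergraph on $n$ vertices has a set of $\Omega((\log n)^{1/(r-2)})$ vertices whose edge density is close to $0$ or to $1$. This is best possible. It was conjectured by Amir, Shapira and Tyomkyn, who proved the case $r=3$.

We also prove that a non-universal $3$-uniform hypergraph has a complete or empty tripartite subgraph with parts of size $\Omega(\log n/\log\log n)$. This too is best possible, and it settles the $3$-uniform case of a conjecture of Conlon, Fox and Sudakov. For $r\ge4$ we improve the exponent of the general bound, but do not reach the conjectured one. The main tool in the $3$-uniform case also gives the optimal dependence on the density in Nikiforov's blow-up theorem, for all graphs.
\end{abstract}

\section{Introduction}\label{sec:intro}

A vertex set in an $r$-uniform hypergraph (an \emph{$r$-graph}) is \emph{homogeneous} if either all or none of its $r$-subsets are edges. Every $n$-vertex graph has a homogeneous set of order $\log n$, and a random graph has no larger ones. A random graph, however, contains every fixed graph as an induced subgraph. Erd\H{o}s and Hajnal \cite{EH} showed that forbidding a single induced subgraph forces much larger homogeneous sets, and conjectured that it forces sets of polynomial size.

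We call an $r$-graph \emph{non-universal} if it is induced $\F$-free for some fixed $r$-graph $\F$, on which all implicit constants may depend. Non-universal hypergraphs were studied from this point of view by Conlon, Fox and Sudakov \cite{CFS}, by R\"odl and Schacht \cite{RS}, and by Amir, Shapira and Tyomkyn \cite{AST}. The last of these papers treats two relaxations of homogeneity. We take them up in turn.

\subsection{Almost homogeneous sets in every uniformity}

A vertex set is \emph{$\eta$-homogeneous} if the edge density inside it is at most $\eta$ or at least $1-\eta$. Mubayi \cite{Mubayi} recently proved that, for fixed $\eta>0$, every $n$-vertex $r$-graph has an $\eta$-homogeneous set of size $\Omega((\log n)^{1/(r-1)})$. Random $r$-graphs show that this is tight.

Non-universal graphs do much better: by a theorem of R\"odl \cite{Rodl} they have $\eta$-homogeneous sets of linear size. The main theorem of \cite{AST} states that non-universal $3$-graphs have $\eta$-homogeneous sets of size $\Omega(\log n)$. Extending an example of R\"odl, the same paper constructs, for each $r\ge3$, non-universal $r$-graphs whose $\frac14$-homogeneous sets all have size $O((\log n)^{1/(r-2)})$, and conjectures that this is the truth. For $r\ge4$ we know of no earlier lower bound beyond the one valid for all $r$-graphs. Our first theorem proves the conjecture.

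\begin{theorem}\label{thm:main}
For every $r\ge3$, every $r$-graph $\F$ and every $\eta>0$ there is $c=c(\F,\eta)>0$ such that every induced $\F$-free $r$-graph on $n$ vertices has an $\eta$-homogeneous set of size at least $c(\log n)^{1/(r-2)}$.
\end{theorem}

As in \cite{AST}, we first find a structure of uniformity $r-1$ on which the hypergraph is nearly homogeneous, and then blow it up. For the first step a weak regularity lemma suffices. The second step rests on Mubayi's proof that dense hypergraphs contain large blow-ups. His theorem itself is not enough, since the blow-up it provides might lie inside the small exceptional part of the structure. We therefore carry out his argument with weights.

\subsection{Complete or empty partite subgraphs}

Write $K^{(r)}_{t,\dots,t}$ for the complete $r$-partite $r$-graph with parts of size $t$. Following \cite{AST}, let $R_{r,\F}(t)$ be the largest order of an induced $\F$-free $r$-graph $\G$ such that $K^{(r)}_{t,\dots,t}$ is a subgraph of neither $\G$ nor its complement $\overline{\G}$. A theorem of Erd\H{o}s \cite{Erdos} gives $R_{r,\F}(t)\le2^{O(t^{r-1})}$ without using $\F$ at all. In the other direction, it is shown in \cite{AST} that for every $r\ge3$ some $\F$ satisfies
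\begin{equation}\label{eq:lower}
R_{r,\F}(t)\ge t^{\Omega(t^{r-2})}\;.
\end{equation}
Conlon, Fox and Sudakov \cite{CFS} conjectured that $R_{r,\F}(t)\le2^{t^{r-2+o(1)}}$ for every $\F$. For $r=3$, R\"odl and Schacht \cite{RS} proved the bound $2^{o(t^2)}$. The best bound so far was $2^{t^{2-\delta}}$, from \cite{CFS}, where $\delta=\delta(\F)>0$ tends to $0$ as $\F$ grows. We prove the conjecture for $r=3$, in a form that matches \eqref{eq:lower}.

\begin{theorem}\label{thm:three}
For every $3$-graph $\F$ there is $C=C(\F)$ such that $R_{3,\F}(t)\le t^{Ct}$ for all $t\ge2$.
\end{theorem}

For $r\ge4$ it was asked in \cite{AST} whether even $R_{r,\F}(t)\le2^{o(t^{r-1})}$ holds. The tools used for Theorem \ref{thm:main} answer this with a power saving, though they fall short of the conjectured exponent.

\begin{theorem}\label{thm:higher}
Let $\F$ be an $r$-graph on $f\ge r\ge3$ vertices and put $m=\binom fr$. Then $R_{r,\F}(t)\le\exp\left(O(t^{r-1-1/m}\log t)\right)$.
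\end{theorem}

Behind Theorem \ref{thm:three} lies a problem about graphs. Let $H[t]$ be the blow-up of a graph $H$ with classes of size $t$. Nikiforov \cite{Nik1,Nik2} proved that a large $n$-vertex graph with $\gamma n^{|V(H)|}$ copies of $H$ contains $H[t]$ with $t\ge c_H(\gamma)\log n$. If $H$ has an edge, random graphs show that $c_H(\gamma)=O(1/\log(1/\gamma))$. Gir\~ao, Hunter and Wigderson \cite{GHW} matched this for triangle-free $H$. For general $H$ the best bound, due to Fox, Wigderson and Zhou \cite{FWZ}, was $c_H(\gamma)\ge\gamma^{1/2+o(1)}$. We need the logarithmic dependence for triangles, and our proof gives it for every graph.

\begin{theorem}\label{thm:nik}
For every graph $H$ there is $c=c(H)>0$ as follows. If $0<\gamma\le\frac12$ and $n$ is large in terms of $H$ and $\gamma$, then every $n$-vertex graph with at least $\gamma n^{|V(H)|}$ copies of $H$ contains $H[t]$ with $t\ge c\log n/\log(1/\gamma)$.
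\end{theorem}

From \cite{FWZ} we borrow the plan of choosing the vertices of the blow-up one at a time, each time passing to subsets that maximize a suitable product of size and density. The new ingredient is a counting lemma for such a maximizer, whose error is small enough to be paid $t$ times. It is in the spirit of the work of Kelley and Meka \cite{KM} and of Kelley, Lovett and Meka \cite{KLM} on spread sets and matrices. The use of high moments and of positive semidefiniteness comes from those papers. In place of their unbalancing step we use a reflection of the plane.

\subsection{Paper overview}

Section \ref{sec:proof} proves Theorem \ref{thm:main}, apart from one lemma, which is the subject of Section \ref{sec:regularity}. Theorems \ref{thm:three}, \ref{thm:higher} and \ref{thm:nik} are proved in Section \ref{sec:partite}, and Section \ref{sec:concluding} collects some final remarks.

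Logarithms are natural, and $[k]=\{1,\dots,k\}$. Given disjoint vertex sets $V_i$, we write $V_I=\prod_{i\in I}V_i$, and $x_I$ for the restriction of a tuple $x$ to the coordinates in $I$. We identify a tuple with its set of entries. Densities, expectations and $L^q$ norms refer to the uniform measure.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We begin by describing the structures of uniformity $r-1$ that we will use.

\begin{definition}[Local set]
Let $V_1,\dots,V_k$ be disjoint vertex sets. A \emph{$b$-labelling} consists of a map $\varphi_I:V_I\to\{0,1\}^b$ for each $(r-1)$-set $I\subseteq[k]$. A set $Z\subseteq V_{[k]}$ is \emph{$b$-local} if, for some $b$-labelling, the labels $\varphi_I(x_I)$ determine whether $x\in Z$.
\end{definition}

The theorem follows from the next two lemmas.

\begin{lemma}\label{lem:local}
For every $r$-graph $\F$, integer $k\ge r$ and $0<\rho<\frac12$ there are $b,M\in\mathbb N$ and $p>0$ as follows. Let $\G$ be an induced $\F$-free $r$-graph on $n\ge M$ vertices. Then there are disjoint vertex sets $V_1,\dots,V_k$ of size $\lfloor n/M\rfloor$, a $b$-local set $Z\subseteq V_{[k]}$ of density at least $p$, and $\G'\in\{\G,\overline{\G}\}$, such that
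\[
\Prob\left(x_e\notin E(\G')\mid x\in Z\right)\le2\rho\qquad\text{for every $r$-set }e\subseteq[k]\;.
\]
\end{lemma}

\begin{lemma}\label{lem:box}
For all $k\ge r\ge3$, $b\in\mathbb N$ and $p,\rho>0$ there is $c'>0$ such that the following holds for large $N$. Let $V_1,\dots,V_k$ have size $N$, let $Z\subseteq V_{[k]}$ be $b$-local of density at least $p$, and let $\beta:V_{[k]}\to[0,1]$ satisfy $\E[\beta\mid Z]\le\rho$. Then there are sets $U_i\subseteq V_i$ of equal size at least $c'(\log N)^{1/(r-2)}$ such that the average of $\beta$ over $U_1\times\dots\times U_k$ is at most $3\cdot2^k\rho$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\eta<1$ and that $n$ is large. Apply Lemma \ref{lem:local} with $k=\lceil r^2/\eta\rceil$ and $\rho=\eta/2^{k+4}$. Let $\beta(x)$ be the fraction of $r$-sets $e\subseteq[k]$ with $x_e\notin E(\G')$, so that $\E[\beta\mid Z]\le2\rho$. Lemma \ref{lem:box} gives sets $U_1,\dots,U_k$ of equal size $\Omega((\log n)^{1/(r-2)})$ on whose product $\beta$ has average at most $6\cdot2^k\rho\le\eta/2$.

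Let $U=\bigcup_iU_i$. Among the $r$-subsets of $U$ that meet $r$ different sets $U_i$, the fraction of non-edges of $\G'$ is exactly this average. The remaining $r$-subsets form at most a $\binom r2/k\le\eta/2$ fraction of all $r$-subsets of $U$. Hence $U$ is $\eta$-homogeneous.
\end{proof}

We prove Lemma \ref{lem:box} now, and Lemma \ref{lem:local} in the next section. A \emph{$u$-array} $X$ consists of $k$ lists $(x_{i,1},\dots,x_{i,u})\in V_i^u$, one for each $i\in[k]$, with repetitions allowed. For $a\in[u]^k$ we write $X_a=(x_{1,a_1},\dots,x_{k,a_k})$. Below, $X$ is always a uniformly random array, and $\Ent$ denotes Shannon entropy. The next lemma is a weighted, entropic form of the main lemma of Mubayi \cite{Mubayi}, and its proof follows his.

\begin{lemma}\label{lem:entropy}
Let $Z\subseteq V_{[k]}$ have density $\mu>0$, and let $W:V_{[k]}\to[0,1]$ be positive on $Z$. Let $J=\{a\in[u]^k:X_a\in Z\}$. Then
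\[
\log\E\prod_{a\in[u]^k}W(X_a)\ge-\frac{\Ent(J)}{\mu}+u^k\,\E[\log W\mid Z]\;.
\]
\end{lemma}

\begin{proof}
For a fixed $S\subseteq[u]^k$ put $\tau(S)=\E\prod_{a\in S}W(X_a)$, and let $\tau=\tau([u]^k)$. For $i\in[k]$ and $v\in[u]$, let $S^{i,v}$ be the set of those $a$ that lie in $S$ after their $i$th coordinate is changed to $v$.

Condition on all lists but the $i$th. The conditional expectation of $\prod_{a\in S}W(X_a)$ factors as $d_1\cdots d_u$, where $d_v$ accounts for the $a\in S$ with $a_i=v$. Since $\E d_v^u=\tau(S^{i,v})$, H\"older's inequality gives $\tau(S)\le\prod_v\tau(S^{i,v})^{1/u}$. Apply this for $i=1,\dots,k$ in turn. We end with one factor of exponent $u^{-k}$ for each $a\in[u]^k$. The set in this factor is $[u]^k$ if $a\in S$, and is empty otherwise. Hence $\tau(S)\le\tau^{|S|/u^k}$.

For each value $S$ that $J$ can take, Jensen's inequality now gives
\[
\frac{|S|}{u^k}\log\tau\ge\log\tau(S)\ge\log\Prob(J=S)+\E\Big[\sum_{a\in S}\log W(X_a)\Bigm|J=S\Big]\;.
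\]
Average this over the distribution of $J$. Each $X_a$ is uniform in $V_{[k]}$, so we obtain $\mu\log\tau\ge-\Ent(J)+\mu u^k\,\E[\log W\mid Z]$.
\end{proof}

Call a $2t$-array \emph{degenerate} if one of its lists has fewer than $t$ distinct entries. Such a list lies inside some $t$-set. So if every $V_i$ has size $N\ge t$, then
\begin{equation}\label{eq:degenerate}
\Prob(X\text{ is degenerate})\le k\binom Nt\left(\frac tN\right)^{2t}\le k\left(\frac{et}N\right)^t\;.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:box}]
Let $t=\lceil c'(\log N)^{1/(r-2)}\rceil$ and $u=2t$, and put $\Lambda=b\binom k{r-1}u^{r-1}/p\ge1$. The set $J$ of Lemma \ref{lem:entropy} is determined by $\binom k{r-1}u^{r-1}$ labels of $b$ bits each, so $\Ent(J)\le p\Lambda$. Let $\bar\beta(X)$ be the average of $\beta(X_a)$ over $a\in[u]^k$. Lemma \ref{lem:entropy} with $W=\exp(-\Lambda\beta/(\rho u^k))$ yields
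\[
\E\exp\left(-\Lambda\bar\beta(X)/\rho\right)\ge e^{-2\Lambda}\;.
\]
The arrays with $\bar\beta(X)>3\rho$ contribute at most $e^{-3\Lambda}$ to this expectation. Therefore
\[
\Prob\left(\bar\beta(X)\le3\rho\right)\ge e^{-2\Lambda}-e^{-3\Lambda}\ge e^{-3\Lambda}\;.
\]
As $\Lambda=O(t^{r-1})$, this exceeds the bound in \eqref{eq:degenerate} when $c'$ is small and $N$ is large. So some non-degenerate array has $\bar\beta(X)\le3\rho$. Let $U_i$ consist of $t$ distinct entries of its $i$th list. The sum of $\beta$ over $U_1\times\dots\times U_k$ is at most $3\rho(2t)^k$, as required.
\end{proof}

\section{Near-homogeneous local sets}\label{sec:regularity}

This section proves Lemma \ref{lem:local}. We first record the form of weak regularity that we need. It is a routine variant of the lemma of Frieze and Kannan \cite{FK}.

\subsection{A weak regularity lemma}

Fix an $r$-graph $\G$ and disjoint non-empty vertex sets $V_1,\dots,V_M$. The letters $e,e'$ will stand for $r$-subsets of $[M]$. A \emph{cell} in $V_e$ is a set of the form
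\[
Y=\{x\in V_e:x_I\in Y_I\text{ for every $(r-1)$-set }I\subseteq e\}\;,\qquad\text{where }Y_I\subseteq V_I\;.
\]
Let $\chi_e:V_e\to\{0,1\}$ be the indicator of the edges of $\G$. Given a labelling, we call a function \emph{$e$-measurable} if it depends only on the labels $\varphi_I(x_I)$ with $I\subseteq e$. We write $D_e$ for the conditional expectation of $\chi_e$ given these labels.

\begin{lemma}\label{lem:weak}
For every $\epsilon>0$ there is a $b$-labelling, with $b=\lceil\binom Mr\epsilon^{-2}\rceil$, such that
\begin{equation}\label{eq:weak}
\Big|\E\Big[(\chi_e-D_e)\,\psi\prod_{e'\ne e}\xi_{e'}\Big]\Big|\le\epsilon
\end{equation}
for every $e$, every $e$-measurable $\psi$ with values in $[0,1]$, and all functions $\xi_{e'}:V_{e'}\to[0,1]$.
\end{lemma}

\begin{proof}
Start with empty labels, and suppose that \eqref{eq:weak} fails for the current labelling. Then it still fails after the coordinates outside $e$ are fixed suitably. Each $\xi_{e'}$ now depends on at most $r-1$ coordinates. Writing each of them as an average of indicators of its level sets, we find a cell $Y\subseteq V_e$ with $|\E[(\chi_e-D_e)\psi\one_Y]|>\epsilon$.

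Append one bit to every label, recording whether $x_I\in Y_I$ when $I\subseteq e$, and equal to $0$ otherwise. Let $D'_e$ be the new conditional expectation. Since $\psi\one_Y$ has become $e$-measurable,
\[
\|D'_e\|_2^2-\|D_e\|_2^2=\|D'_e-D_e\|_2^2\ge\left|\E[(D'_e-D_e)\psi\one_Y]\right|^2=\left|\E[(\chi_e-D_e)\psi\one_Y]\right|^2>\epsilon^2\;.
\]
No other $\|D_{e'}\|_2$ decreases, and $\sum_e\|D_e\|_2^2\le\binom Mr$. So the process stops within $b$ steps, and we pad the labels with zeros.
\end{proof}

\subsection{Proof of Lemma \ref{lem:local}}

\begin{proof}
Let $f=|V(\F)|$ and $m=\binom fr$; we may assume that $f\ge r$. By Ramsey's theorem there is an $M$ such that every colouring of the $r$-subsets of $[M]$ in red, blue and green has a red $k$-clique, a blue $k$-clique or a green $f$-clique. Set
\[
p=\frac1{4\binom Mk}\qquad\text{and}\qquad\epsilon=\min\left\{\rho p\;,\ \frac{\rho^m}{2m\binom Mf}\right\}\;.
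\]
Take disjoint vertex sets $V_1,\dots,V_M$ of size $\lfloor n/M\rfloor$, and apply Lemma \ref{lem:weak}. Each $x\in V_{[M]}$ defines a colouring in which $e$ is red if $D_e(x_e)\ge1-\rho$, blue if $D_e(x_e)\le\rho$, and green otherwise.

Fix an $f$-set $S\subseteq[M]$ and identify it with $V(\F)$. For $e\subseteq S$, let $(\chi^*_e,D^*_e)$ be $(\chi_e,D_e)$ if $e$ is an edge of $\F$, and $(1-\chi_e,1-D_e)$ otherwise. Since $\G$ is induced $\F$-free, $\prod_{e\subseteq S}\chi^*_e$ vanishes identically. Replacing the factors one at a time and using \eqref{eq:weak}, we get $\E\prod_{e\subseteq S}D^*_e\le m\epsilon$. When $S$ is a green clique this product is at least $\rho^m$, so $S$ is a green clique with probability at most $m\epsilon\rho^{-m}$.

It follows that with probability at least $\frac12$ there is no green $f$-clique, and hence there is a red or a blue $k$-clique. So some fixed $k$-set, say $[k]$, is a clique of some fixed colour with probability at least $p$. Suppose the colour is red; the blue case is the same with $\overline{\G}$ in place of $\G$. Let
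\[
Z=\{x\in V_{[k]}:D_e(x_e)\ge1-\rho\text{ for every }e\subseteq[k]\}\;.
\]
This set is $b$-local and has density $\mu\ge p$. Its indicator is a product of $e$-measurable functions, one for each $e\subseteq[k]$. So for each such $e$, \eqref{eq:weak} gives
\[
\E[(1-\chi_e)\one_Z]\le\E[(1-D_e)\one_Z]+\epsilon\le\rho\mu+\rho p\le2\rho\mu\;.\qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{thm:three}, \ref{thm:higher} and \ref{thm:nik}}\label{sec:partite}

The core of this section is the following proposition. It finds one class of a blow-up in a graph while avoiding a small set of forbidden cliques. We deduce the theorems first and prove the proposition afterwards.

\begin{proposition}\label{prop:key}
For every $k\ge1$ there is $K=K(k)$ as follows. Let $0<\gamma\le\frac12$, let $t\ge K\log(1/\gamma)$ be an integer, and let $G$ be a graph on disjoint classes $V_0,\dots,V_k$, each of size at least $\gamma^{-Kt}$. Suppose that the cliques of $G$ have density at least $\gamma$ in $V_0\times\dots\times V_k$, and that $\B\subseteq V_0\times\dots\times V_k$ is a set of cliques of density at most $\gamma^K/t$.

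Then there are a $t$-set $U\subseteq V_0$, sets $A_j\subseteq V_j$ with $|A_j|\ge\gamma^{Kt}|V_j|$ for $j\in[k]$, and a set $E\subseteq A_1\times\dots\times A_k$ of density at least $\gamma^4$, such that every member of $U\times E$ is a clique outside $\B$.
\end{proposition}

\begin{corollary}\label{cor:clique}
For every $k\ge1$ there is $L=L(k)$ as follows. Let $0<\gamma\le\frac12$, let $t\ge L\log(1/\gamma)$ be an integer, and let $G$ be a graph on disjoint classes $V_1,\dots,V_k$ of size at least $\gamma^{-Lt}$ whose cliques have density at least $\gamma$ in $V_{[k]}$. Then $G$ contains $K_k[t]$ with one class in each $V_i$.
\end{corollary}

\begin{proof}
For $k=1$ take $L=1$. Given $k+1$ classes, apply Proposition \ref{prop:key} with $\B=\emptyset$, and let $A'_j$ be the common neighbourhood of $U$ in $A_j$. Then $E\subseteq A'_1\times\dots\times A'_k$. So $|A'_j|\ge\gamma^4|A_j|$, and cliques have density at least $\gamma^4$ in this product. Induction, with $\gamma^4$ in place of $\gamma$, shows that we may take $L(k+1)=K(k)+4+4L(k)$.
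\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nik}]
Identify $V(H)$ with $[k]$. By averaging, there are disjoint sets $V_1,\dots,V_k$ of size $\lfloor n/k\rfloor$ such that for at least a $\gamma$-fraction of the $x\in V_{[k]}$, the map $i\mapsto x_i$ is an embedding of $H$. Add all edges between $V_i$ and $V_j$ whenever $ij$ is a non-edge of $H$. Now apply Corollary \ref{cor:clique} with the largest $t$ satisfying $\gamma^{-Lt}\le\lfloor n/k\rfloor$. For large $n$ we have $t\ge L\log(1/\gamma)$, and the resulting $K_k[t]$ contains a copy of $H[t]$ that uses no added edge.
\end{proof}

For the other two theorems we need a cell on which $\G$ is nearly homogeneous. A statement of this kind for $r=3$ appears in \cite{CFS}. The freedom to choose the thresholds below lets us make the exceptional set much smaller than any fixed power of the density of the cell. By the \emph{colour} of an $r$-set we mean whether or not it is an edge of $\G$.

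\begin{lemma}\label{lem:cell}
Let $\F$ be an $r$-graph on $f\ge r$ vertices, let $m=\binom fr$, and let $1=\theta_0\ge\theta_1\ge\dots\ge\theta_m>0$. If $\G$ is an induced $\F$-free $r$-graph on $n\ge f$ vertices, then there are $j\in[m]$, $r$ disjoint vertex sets of size $\lfloor n/f\rfloor$, and a cell $Z$ in their product, such that $Z$ has density at least $\theta_{j-1}/2$ and one of the two colours occupies at most a $2\theta_j/\theta_{j-1}$ fraction of $Z$.
\end{lemma}

\begin{proof}
Identify $V(\F)$ with $[f]$, list its $r$-subsets as $e_1,\dots,e_m$, and take disjoint sets $V_1,\dots,V_f$ of size $\lfloor n/f\rfloor$. Let $S_j$ be the set of $x\in V_{[f]}$ such that, for all $i\le j$, the set $x_{e_i}$ is an edge of $\G$ exactly when $e_i$ is an edge of $\F$. Write $\mu$ for density. Then $\mu(S_0)=1$ and $\mu(S_m)=0$, so there is a first $j$ with $\mu(S_j)<\theta_j$, and $j\ge1$. For $\kappa=\theta_{j-1}/(2\theta_j)$ we have $\mu(S_{j-1})-\kappa\mu(S_j)\ge\theta_{j-1}/2$.

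By averaging, we can fix the coordinates outside $e_j$ so that the resulting sections $Z,Z'\subseteq V_{e_j}$ of $S_{j-1},S_j$ satisfy $\mu(Z)-\kappa\mu(Z')\ge\theta_{j-1}/2$. Every $e_i$ with $i<j$ meets $e_j$ in at most $r-1$ elements, so $Z$ is a cell. The set $Z'$ consists of the members of $Z$ having the colour that $\F$ gives to $e_j$, and $\mu(Z')\le\mu(Z)/\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Let $K=K(2)$ and $L=L(2)$. Since $R_{3,\F}$ is finite and non-decreasing, we may assume that $t$ is large. We may also assume that $f=|V(\F)|\ge3$. Define $\theta_0=1$ and $\theta_j=(\theta_{j-1}/2)^{K+1}/t$. Then every $\theta_j/2$ with $j\le\binom f3$ is at least $t^{-C_0}$, for some $C_0=C_0(\F)$.

Let $\G$ be induced $\F$-free on $n\ge t^{Ct}$ vertices. Apply Lemma \ref{lem:cell} and put $\gamma=\theta_{j-1}/2$. The cell $Z$ is the set of triangles of a tripartite graph, and it has density at least $\gamma$. The set $\B$ of its triangles having the rare colour has density at most $2\theta_j/\theta_{j-1}=\gamma^K/t$. Since $\gamma\ge t^{-C_0}$, for large $C$ and $t$ the three classes have size at least $\gamma^{-(K+4L)t}$, and $t\ge(K+4L)\log(1/\gamma)$.

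Proposition \ref{prop:key} gives a $t$-set $U$ and a bipartite graph $E$ of density at least $\gamma^4$ between sets of size at least $\gamma^{-4Lt}$. By Corollary \ref{cor:clique}, $E$ contains $K_{t,t}$. No triple in $U\times E$ has the rare colour, so $U$ and this $K_{t,t}$ form a $K^{(3)}_{t,t,t}$ in $\G$ or in $\overline{\G}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:higher}]
Let $t$ be large, let $\rho=t^{-1/m}\le\frac12$, and let $\G$ be induced $\F$-free on $n$ vertices. Lemma \ref{lem:cell} with $\theta_j=(\rho/2)^j$ gives a cell $Z$ of density $\mu\ge2^{-m}\rho^{m-1}$ in which the rare colour occupies at most a $\rho$-fraction. Let $Z^*$ be the rest of $Z$; its density is at least $\mu/2$.

For a random $2t$-array $X$ on these $r$ classes, let $J=\{a:X_a\in Z\}$ and $J^*=\{a:X_a\in Z^*\}$. The set $J$ is determined by $r(2t)^{r-1}$ bits. Writing $h_2$ for the binary entropy function, subadditivity gives
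\[
\Ent(J^*)\le\Ent(J)+\Ent(J^*\mid J)\le r(2t)^{r-1}+(2t)^r\mu\,h_2(\rho)\;.
\]
Apply Lemma \ref{lem:entropy} to $Z^*$, with $W$ its indicator. The probability that every $X_a$ lies in $Z^*$ is at least
\[
\exp\left(-2r(2t)^{r-1}/\mu-2(2t)^rh_2(\rho)\right)\ge\exp\left(-O(t^{r-1/m}\log t)\right)\;.
\]
If $\log n\ge Ct^{r-1-1/m}\log t$ with $C$ large, this exceeds the bound in \eqref{eq:degenerate}. So some non-degenerate array has all its tuples in $Z^*$, and it contains a $K^{(r)}_{t,\dots,t}$ of one colour.
\end{proof}

The proof of Proposition \ref{prop:key} needs the following counting lemma, whose proof we postpone to the end of the section. In it, $a$ ranges over $A_0$ and $x=(x_1,\dots,x_k)$ ranges over $A_1\times\dots\times A_k$. The function $\omega$ may take negative values.

\begin{lemma}\label{lem:count}
Let $\ell\ge1$, and let $s\ge10k^2\ell$ be an integer divisible by $4$. Let $\omega$ be a real function on $A_0\times\dots\times A_k$ with $\E\omega=1$, such that
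\begin{equation}\label{eq:spread}
\E\Big[\omega\prod_{i=0}^k\alpha_i\Big]\le\Big(\prod_{i=0}^k\E\alpha_i\Big)^{1-1/s}\qquad\text{for all }\alpha_i:A_i\to[0,1]\;.
\end{equation}
Suppose that the marginals $g_j(a,x_j)=\E[\omega\mid a,x_j]$ and $h(x)=\E[\omega\mid x]$ take values in $[0,e^\ell]$. Then, with $C_k=60\cdot3^kk^2$,
\[
\E\Big[h(x)\prod_{j=1}^kg_j(a,x_j)\Big]\ge1-\frac{C_k\ell}s\;.
\]
\end{lemma}

We will also use an elementary fact, obtained by integrating the tail. If $Y\ge0$ satisfies $\Prob(Y\ge z)\le Qz^{-s}$ for all $z>0$, then
\begin{equation}\label{eq:tail}
\E Y^q\le\frac s{s-q}\,Q^{q/s}\qquad\text{for }0<q<s\;.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $D$ be a multiple of $4$ that is large in terms of $k$, and let $K$ be large in terms of $k$ and $D$. Set
\[
\ell=4\log(1/\gamma)\;,\qquad s=Dt\;,\qquad\lambda=se^{(k+1)\ell}\;,
\]
and note that $1\le\ell\le t$. Call a clique in $V_0\times\dots\times V_k$ \emph{bad} if it lies in $\B$, and \emph{good} otherwise. Give good cliques weight $1$ and bad cliques weight $-\lambda$.

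\medskip\noindent\textbf{States.}
A \emph{state} $\sigma$ consists of non-empty sets $A_i\subseteq V_i$ for $0\le i\le k$, a set $E\subseteq A_1\times\dots\times A_k$ of cliques of $G$, and sets $E_j\subseteq A_0\times A_j$ of edges of $G$ for $j\in[k]$. A \emph{substate} is a state obtained by shrinking some of these sets. The \emph{cliques of $\sigma$} are the tuples $(a,x)$ with $x\in E$ and $(a,x_j)\in E_j$ for all $j$. Let $w_\sigma$ be the function on $A_0\times\dots\times A_k$ that equals the weight on the cliques of $\sigma$ and vanishes elsewhere. Put
\[
d(\sigma)=\E w_\sigma\;,\qquad\nu(\sigma)=\prod_{i=0}^k\frac{|A_i|}{|V_i|}\;,\qquad\Phi(\sigma)=d(\sigma)\,\nu(\sigma)^{1/s}\;.
\]
Both $d$ and $\nu$ are at most $1$, so
\begin{equation}\label{eq:sizes}
\Phi(\sigma)\ge e^{-\ell}\quad\text{implies}\quad d(\sigma)\ge e^{-\ell}=\gamma^4\ \text{ and }\ \nu(\sigma)\ge e^{-s\ell}=\gamma^{4Dt}\;.
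\end{equation}
Let $\Phi^*(\sigma)\ge0$ be the maximum of $\Phi$ over the substates of $\sigma$. For all $\alpha_i:A_i\to[0,1]$ we have
\begin{equation}\label{eq:round}
\E\Big[w_\sigma\prod_i\alpha_i\Big]\le\Phi^*(\sigma)\,\nu(\sigma)^{-1/s}\Big(\prod_i\E\alpha_i\Big)^{1-1/s}\;.
\end{equation}
Indeed, when the $\alpha_i$ are indicators of subsets, this says that the substate induced on these subsets has $\Phi\le\Phi^*(\sigma)$. In general, write each $\alpha_i$ as an average of indicators of its level sets, and use the concavity of $y^{1-1/s}$ in each factor.

Let $\sigma_0$ be the state in which all the sets are as large as possible. For large $K$,
\[
\Phi(\sigma_0)\ge\gamma-(\lambda+1)\gamma^K/t\ge\gamma-2D\gamma^{K-4(k+1)}\ge\gamma^2=e^{-\ell/2}\;.
\]
We will find distinct vertices $a_1,\dots,a_t\in V_0$ and states $\sigma_1,\dots,\sigma_t$, each a substate of the one before, such that for every $i$
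\begin{enumerate}
\item[(i)] $\Phi(\sigma_i)\ge e^{-\ell/(2t)}\,\Phi(\sigma_{i-1})$, and
\item[(ii)] $(a_i,x)$ is a good clique of $G$ for every $x$ in the set $E$ of $\sigma_i$.
\end{enumerate}
This suffices. We then have $\Phi(\sigma_t)\ge e^{-\ell}$, and the set $E$ of $\sigma_t$ has density at least $d(\sigma_t)$. By \eqref{eq:sizes} and (ii), the set $U=\{a_1,\dots,a_t\}$ and the sets $A_j$ and $E$ of $\sigma_t$ are as required.

\medskip\noindent\textbf{Choosing the next vertex.}
Suppose that $\sigma_{i-1}$ has been found, where $i\le t$. Let $\sigma$ be a substate of it that maximizes $\Phi$. Then $\Phi^*(\sigma)=\Phi(\sigma)\ge e^{-\ell}$. From now on $A_0,\dots,A_k$ and $E,E_j$ refer to $\sigma$.

Put $\omega=w_\sigma/d(\sigma)$ and define its marginals $g_j$ and $h$ as in Lemma \ref{lem:count}. By \eqref{eq:round}, $\omega$ satisfies \eqref{eq:spread}. By \eqref{eq:sizes}, the marginals are at most $e^\ell$. They are also non-negative: if $g_j(a,x_j)<0$ or $h(x)<0$, then deleting $(a,x_j)$ from $E_j$, or $x$ from $E$, would increase $\Phi$. So Lemma \ref{lem:count} applies to the function
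\[
P(a,x)=h(x)\prod_{j=1}^kg_j(a,x_j)\;.
\]
This function lies between $0$ and $e^{(k+1)\ell}$, and it vanishes outside the cliques of $\sigma$.

Since $d(\sigma)>0$, the bad cliques of $\sigma$ have density at most $1/\lambda$ in $A_0\times\dots\times A_k$. They therefore contribute at most $1/s$ to $\E P$. Also $|A_0|\ge\gamma^{(4D-K)t}\ge ste^{(k+1)\ell}$ for large $K$, so the tuples with $a\in\{a_1,\dots,a_{i-1}\}$ contribute at most $1/s$. Define
\[
\Gamma(a)=\E_x\big[P(a,x)\,\one_{\{(a,x)\text{ is a good clique}\}}\big]
\]
for $a\in A_0\setminus\{a_1,\dots,a_{i-1}\}$, and $\Gamma(a)=0$ for the other $a\in A_0$. We have shown that
\begin{equation}\label{eq:Gamma}
\E\,\Gamma\ge1-(C_k+2)\ell/s\;.
\end{equation}

For $a\in A_0$, let $\sigma^a$ be obtained from $\sigma$ by keeping in $E$ only those $x$ for which $(a,x)$ is a good clique of $G$. Write $\deg(a)=\E[\omega\mid a]$, and note that this equals $\E_{x_j}g_j(a,x_j)$ for every $j$. Apply \eqref{eq:round} to $\sigma^a$, with $\alpha_0=1$ and $\alpha_j=e^{-\ell}g_j(a,\cdot)$ for $j\in[k]$. Its left side is at least $d(\sigma)e^{-k\ell}\Gamma(a)$, and $\E\alpha_j=e^{-\ell}\deg(a)$. Rearranging,
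\begin{equation}\label{eq:step}
\Phi(\sigma)\,\Gamma(a)\le\Phi^*(\sigma^a)\,e^{k\ell/s}\deg(a)^{k(1-1/s)}\;.
\end{equation}
Taking $\alpha_0$ in \eqref{eq:spread} to be the indicator of $\{\deg\ge z\}$, and all other $\alpha_j=1$, we get $\Prob(\deg\ge z)\le z^{-s}$. By \eqref{eq:tail}, $\E\deg^{k(1-1/s)}\le s/(s-k)$.

Choose $a_i\in A_0\setminus\{a_1,\dots,a_{i-1}\}$ maximizing $\Phi^*(\sigma^{a_i})$. Averaging \eqref{eq:step} over $a$ and using \eqref{eq:Gamma}, we obtain
\[
\frac{\Phi^*(\sigma^{a_i})}{\Phi(\sigma)}\ge\left(1-\frac{(C_k+2)\ell}s\right)\left(1-\frac ks\right)e^{-k\ell/s}\ge e^{-\ell/(2t)}\;.
\]
The last inequality holds because $1\le\ell\le t$ and $s=Dt$ with $D$ large. Let $\sigma_i$ be a substate of $\sigma^{a_i}$ that maximizes $\Phi$. It satisfies (i) and (ii).
\end{proof}

It remains to prove the counting lemma.

\begin{proof}[Proof of Lemma \ref{lem:count}]
Let $q=s/2$, an even integer. We first bound the moments of weighted common neighbourhoods from above, and then turn these upper bounds into a lower bound.

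\medskip\noindent\textbf{Upper bounds.}
Let $j_1,\dots,j_p\in[k]$, with repetitions allowed, and let $y_i\in A_{j_i}$ be independent and uniform. We claim that
\begin{equation}\label{eq:moment}
T_p=\E_a\prod_{i=1}^pg_{j_i}(a,y_i)\qquad\text{satisfies}\qquad\E T_p^q\le e^{p^2\ell}\;.
\end{equation}
For $p=0$ this is trivial. For $p\ge1$, fix $y_1,\dots,y_{p-1}$ and $z>0$, and let $\pi$ be the density of the set of $y_p$ with $T_p\ge z$. Apply \eqref{eq:spread} with $\alpha_{j_p}$ the indicator of this set, with $\alpha_0=e^{-(p-1)\ell}\prod_{i<p}g_{j_i}(\cdot,y_i)$, and with all other $\alpha_i=1$. This gives
\[
e^{-(p-1)\ell}z\pi\le\left(e^{-(p-1)\ell}\,T_{p-1}\,\pi\right)^{1-1/s}\;,\qquad\text{that is,}\qquad\pi\le e^{(p-1)\ell}\,T_{p-1}^{s-1}\,z^{-s}\;.
\]
By \eqref{eq:tail}, Jensen's inequality and induction,
\[
\E T_p^q\le2e^{(p-1)\ell/2}\left(\E T_{p-1}^q\right)^{1-1/s}\le2e^{(p-1)\ell/2+(p-1)^2\ell}\le e^{p^2\ell}\;.
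\]
This proves \eqref{eq:moment}. In particular, $\|T_p\|_q\le e^{8k^2\ell/s}$ whenever $p\le2k$.

\medskip\noindent\textbf{The reflection.}
For real $y$ put $\phi(y)=(\sqrt3/2,\,y/2)\in\mathbb R^2$. Then $\phi(1)$ is a unit vector. Let $R$ be the reflection in the line that it spans, so that $Rv=2\langle v,\phi(1)\rangle\phi(1)-v$. A direct calculation gives
\begin{equation}\label{eq:reflect}
\langle\phi(y),\phi(z)\rangle=\frac{3+yz}4\qquad\text{and}\qquad\langle\phi(y),R\phi(z)\rangle=\frac{3+3y+3z-yz}8\;.
\end{equation}
What matters is the sign of $yz$ in the second identity.

Fix $2\le j\le k$, and abbreviate $g_{<j}=\prod_{i<j}g_i(a,x_i)$ and $g_j=g_j(a,x_j)$. Regard $u=\phi(g_{<j})$ and $v=R\phi(g_j)$ as functions of $a$, that is, as vectors in $L^2(A_0;\mathbb R^2)$. The vector $u$ depends only on $x_1,\dots,x_{j-1}$ and $v$ depends only on $x_j$, so for uniform $x$ they are independent. Let $u',v'$ be independent copies of them. By Cauchy--Schwarz,
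\[
\E\langle u,v\rangle^q=\left\langle\E u^{\otimes q},\E v^{\otimes q}\right\rangle\le\left(\E\langle u,u'\rangle^q\right)^{1/2}\left(\E\langle v,v'\rangle^q\right)^{1/2}\;.
\]
Since $R$ is orthogonal, the first identity in \eqref{eq:reflect} shows that each of $\langle u,u'\rangle$ and $\langle v,v'\rangle$ has the form $(3+T_p)/4$ with $p\le2k$. As $q$ is even, it follows that $\|\langle u,v\rangle\|_q\le e^{8k^2\ell/s}$. Moreover $\E h=1$ and $0\le h\le e^\ell$, so $\|h\|_{q/(q-1)}\le e^{\ell/q}$. H\"older's inequality now yields
\begin{equation}\label{eq:holder}
\E\big[h\,\langle u,v\rangle\big]\le e^{10k^2\ell/s}\le1+\epsilon\;,\qquad\text{where }\epsilon=20k^2\ell/s\;.
\end{equation}

\medskip\noindent\textbf{The lower bound.}
Let $\Lambda_j=\E[h\,g_1\cdots g_j]$. The functions $h$ and $g_j$ have the same marginal $\E[\omega\mid x_j]$ on $A_j$. Hence for every $j\in[k]$,
\[
\E[h\,g_j]=\E\big[(\E[\omega\mid x_j])^2\big]\ge1\;,
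\]
and in particular $\Lambda_1\ge1$. For $j\ge2$, the second identity in \eqref{eq:reflect} turns \eqref{eq:holder} into
\[
3+3\Lambda_{j-1}+3\,\E[h\,g_j]-\Lambda_j\le8(1+\epsilon)\;.
\]
Therefore $1-\Lambda_j\le3(1-\Lambda_{j-1})+8\epsilon$. Iterating, $1-\Lambda_k\le3^{k+1}\epsilon=C_k\ell/s$.
\end{proof}

\section{Concluding Remarks}\label{sec:concluding}

The conjecture of Conlon, Fox and Sudakov remains open for $r\ge4$, where there is still a gap between \eqref{eq:lower} and Theorem \ref{thm:higher}. We expect the lower bound $t^{\Omega(t^{r-2})}$ to be the truth. By Lemma \ref{lem:cell}, it would be enough to prove the following for some $K=K(r)$. In $r$ classes of size at least $(t/\gamma)^{Kt^{r-2}}$, every cell of density $\gamma$ contains a product of $r$ sets of size $t$ that avoids any prescribed set of density $(\gamma/t)^K$. This would be a hypergraph version of Theorem \ref{thm:nik} with forbidden tuples. We were not able to prove a hypergraph version of Lemma \ref{lem:count} whose error is linear in $1/s$, which is what our approach needs.

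When $\F$ is complete, the rare colour in Lemma \ref{lem:cell} is always that of the edges, so the proof of Theorem \ref{thm:three} finds an \emph{empty} tripartite subgraph. The example in \cite{AST} that gives \eqref{eq:lower} for $r=3$ has no $K_4^{(3)}$. Together these determine the growth of an off-diagonal Ramsey number:
\[
r\big(K_f^{(3)},K^{(3)}_{t,t,t}\big)=t^{\Theta(t)}\qquad\text{for every fixed }f\ge4\;.
\]
Fox and He \cite{FH} obtained bounds of this order with the link hypergraph of a non-bipartite graph in place of $K_f^{(3)}$.

Finally, the constant in Theorem \ref{thm:main} depends on $\eta$ through an $r$-graph Ramsey number. Our proof therefore says nothing about another question from \cite{CFS}: whether non-universal $3$-graphs have exactly homogeneous sets of size $\omega(\log\log n)$.

\begin{thebibliography}{99}

\bibitem{AST} M.~Amir, A.~Shapira and M.~Tyomkyn, Two Erd\H{o}s--Hajnal-type theorems in hypergraphs, J. Combin. Theory Ser. B 146 (2021), 417--438.

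\bibitem{CFS} D.~Conlon, J.~Fox and B.~Sudakov, Erd\H{o}s--Hajnal-type theorems in hypergraphs, J. Combin. Theory Ser. B 102 (2012), 1142--1154.

\bibitem{Erdos} P.~Erd\H{o}s, On extremal problems of graphs and generalized graphs, Israel J. Math. 2 (1964), 183--190.

\bibitem{EH} P.~Erd\H{o}s and A.~Hajnal, Ramsey-type theorems, Discrete Appl. Math. 25 (1989), 37--52.

\bibitem{FH} J.~Fox and X.~He, Independent sets in hypergraphs with a forbidden link, Proc. London Math. Soc. 123 (2021), 384--409.

\bibitem{FWZ} J.~Fox, Y.~Wigderson and Y.~Zhou, Finding blowups one vertex at a time, arXiv:2605.23301.

\bibitem{FK} A.~Frieze and R.~Kannan, Quick approximation to matrices and applications, Combinatorica 19 (1999), 175--220.

\bibitem{GHW} A.~Gir\~ao, Z.~Hunter and Y.~Wigderson, Blowups of triangle-free graphs, arXiv:2408.12913.

\bibitem{KLM} Z.~Kelley, S.~Lovett and R.~Meka, Explicit separations between randomized and deterministic number-on-forehead communication, Proceedings of STOC 2024.

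\bibitem{KM} Z.~Kelley and R.~Meka, Strong bounds for 3-progressions, Proceedings of FOCS 2023.

\bibitem{Mubayi} D.~Mubayi, Large blow-ups of uniform hypergraphs, arXiv:2611.33108.

\bibitem{Nik1} V.~Nikiforov, Graphs with many $r$-cliques have large complete $r$-partite subgraphs, Bull. Lond. Math. Soc. 40 (2008), 23--25.

\bibitem{Nik2} V.~Nikiforov, Graphs with many copies of a given subgraph, arXiv:0711.3493.

\bibitem{Rodl} V.~R\"odl, On universality of graphs with uniformly distributed edges, Discrete Math. 59 (1986), 125--134.

\bibitem{RS} V.~R\"odl and M.~Schacht, Complete partite subgraphs in dense hypergraphs, Random Structures Algorithms 41 (2012), 557--573.

\end{thebibliography}
\end{document}
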